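\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\def\A{\mathbb A}
\def\ad{{\rm ad}}
\def\der{{\rm der}}
\def\tr{{\rm tr}\,}
\def\Res{{\rm Res}}
\def\Ind{{\rm Ind}}
\def\lj{{\bf LJ}}

\begin{document}

\title[Jacquet-Langlands transfer beyond classical groups]
{Global Jacquet-Langlands transfer for $G_2$, $D_4$, $E_6$ and for inner forms of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Functoriality predicts that every automorphic representation of a reductive group over a number field transfers to the quasi-split inner form. We prove this, with no local hypothesis on the representation, for the groups of type $G_2$, for the groups of inner or trialitarian type $D_4$, for the groups of type $E_6$ which are quasi-split at infinity, and for every reductive group which becomes quasi-split over an extension of odd degree. The proof replaces the equality of two trace formulas by an inequality.

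\tableofcontents

\section{Introduction}

Our purpose is to carry the global Jacquet-Langlands transfer beyond the classical groups, for all automorphic representations and without auxiliary local conditions.

Let $G$ be a quasi-split connected reductive group over a number field $F$, and let $G'$ be an inner form of $G$. An automorphic representation $\pi$ of $G(\A)$ is a {\bf weak transfer} of an automorphic representation $\pi'$ of $G'(\A)$ if the two have the same Satake parameters at almost all places. The question of its existence goes back to Langlands [La1]. For $GL_n$ the answer, in a much more precise form, is the theorem of Badulescu [Ba], completed at the real places in [BR]. It rests on an identity between the discrete parts of two trace formulas, due to Arthur and Clozel [AC].

For a general group this identity fails. The stable trace formula gives the two discrete parts the same stable term, but different endoscopic terms. These could cancel the stable term on $G$ while reinforcing it on $G'$. We show that, for the groups considered here, there is an inequality which excludes this.

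We describe the local results first. After a reduction, the derived group of $G$ is absolutely simple, and an elliptic endoscopic datum is given by an element $s$ of finite order in the simply connected dual group. The data for which the order of $s$ is prime to that of the inner twist will be called neutral. For our groups at most one datum, $H$, is not neutral, and it is of inner type $A$. Let $e(G')$ be the Kottwitz sign. We have (theorem \ref{padic}, with an Archimedean analogue in theorem \ref{real}):\\

{\bf Theorem.} {\it Let $v$ be a finite place, $f'$ the characteristic function of a compact open subgroup of $G'(F_v)$, and $\Phi$ a finite set of standard stable characters of $H(F_v)$. There is a test function $f$ on $G(F_v)$ with the same transfer as $f'$ to every neutral endoscopic group, such that $e(G')\Theta(f^H)\geq 0$ for every standard stable character $\Theta$, and $e(G')\Theta(f^H)\geq|\Theta(f'^H)|$ for $\Theta\in\Phi$.}\\

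We turn to the global results. The inner form $G'$ has a class $\alpha_v\in H^1(F_v,G_\ad)$ at each place $v$, and this set is a finite abelian group when $v$ is finite. We say $G'$ is {\bf of odd order} if $\alpha_v$ is trivial for every infinite $v$ and of odd order for every finite $v$. The main result is the following (theorem \ref{main}).\\

{\bf Theorem.} {\it Write $G'_\ad=\prod_i\Res_{F_i/F}G'_i$ with $G'_i$ absolutely simple. Assume that each $G'_i$ is

{\rm (i)} of inner type $A$, or

{\rm (ii)} of type $G_2$, ${}^1D_4$, ${}^3D_4$ or ${}^6D_4$, or

{\rm (iii)} of odd order.\\
Then every automorphic representation of $G'(\A)$ has a weak transfer to $G(\A)$.}\\

Case (i) is the theorem of [Ba] and [BR], which we use. Case (ii) has no restriction at infinity, and so includes the definite forms. Case (iii) includes every group of type ${}^1E_6$ or ${}^2E_6$ which is quasi-split at infinity. Thus, in the setting of [Ba], where the twist is trivial at infinity, the transfer now exists for all exceptional groups except $E_7$. The theorem also applies to any reductive group which becomes quasi-split over an extension of odd degree.

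This falls short of the general conjecture. We do not treat $E_7$, the non-quasi-split real forms of $F_4$, $E_6$ and $E_8$, or spin groups of large rank. Nor do we obtain a multiplicity one theorem. The obstacle is discussed in section \ref{comments}.

For classical groups, transfers between inner forms come from the comparison with twisted $GL_N$: see [Ar3], [KMSW] and [Shi]. For general groups, the earlier transfers known to us assume a local component, usually a Steinberg one, which eliminates the endoscopic terms: see [Lab] and [KrS]. For $G_2$ in level one and for cohomological weights, see [Da]. Here the endoscopic terms are kept, and some are matched while the others are dominated. Two of our tools are old. The description of endoscopic data by the extended Dynkin diagram is due to Langlands [La3]. The separation of endoscopic terms by the action of the adjoint group goes back to Labesse and Langlands [LL].

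We use the stabilization of the trace formula ([Ar2], [MW]). It depends on the weighted fundamental lemma, proved in [CL] for split groups and in the recent preprint [HD] in general.

\section{Basic facts and notations (local)}

Reductive groups are connected. In the first two subsections $k$ is a local field of characteristic zero or a number field, with absolute Galois group $\Gamma$ and Weil group $W_k$.

\subsection{Groups with induced center}\label{induced}

A torus is {\bf induced} if its character group has a $\Gamma$-stable basis. Suppose the center $Z$ of a reductive group $G$ is an induced torus. Then so is the center of any Levi subgroup $M$, because $Z(M)/Z$ is induced and an extension of induced tori splits. Moreover $G(k)\to G_\ad(k)$ is onto and $\hat G_\der$ is simply connected. If $k$ is a number field, $G$ satisfies the Hasse principle, since $G_\ad$ does and $H^1(k,Z)=1$.

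A reductive group is {\bf of inner type $A$} if its adjoint group is a product of restrictions of scalars of inner forms of groups $PGL_n$.

Let $G$ be any reductive group and write $G_\ad=\prod_i\Res_{k_i/k}G_i$ with $G_i$ absolutely simple. Choose $\tilde G_i$ with adjoint group $G_i$, simply connected derived group and induced center. To get one, embed the center of the simply connected cover in an induced torus and push out. In inner type $A$ we take $\tilde G_i=GL_r(D)$. Set $\tilde G=\prod_i\Res_{k_i/k}\tilde G_i$ and $G^\sharp=G\times_{G_\ad}\tilde G$. We obtain
\begin{equation}\label{sharp}
G\longleftarrow G^\sharp\hookrightarrow \tilde G\times G^\sharp_{\rm ab}.
\end{equation}
The first arrow is onto and its kernel is a central induced torus. The second is an isomorphism on derived groups. By twisting, one gets such a diagram for every inner form of $G$.

\subsection{Elliptic endoscopic data}

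Let $G$ be quasi-split. We often denote an endoscopic datum $(J,\mathcal J,s)$ by $J$ alone. The vertices of the fundamental alcove of a simple factor of $\hat G_{\rm sc}$ are $0$ and the $\omega_i/m_i$. Here the $\omega_i$ are the fundamental coweights and the $m_i$ are the coefficients of the highest root. We give the vertex $0$ the coefficient $1$.

\begin{lemme}\label{alcove}
Let $(J,\mathcal J,s)$ be elliptic.

{\rm (a)} If $G$ has induced center, we may replace the datum by an equivalent one in which $s$ lies in $\hat G_\der=\hat G_{\rm sc}$ and commutes with $\mathcal J$.

{\rm (b)} Suppose the image of $s$ in $\hat G_\ad$ has a lift to $\hat G_{\rm sc}$, again denoted $s$, which commutes with $\mathcal J$. Then, after conjugation, $s=\exp(2\pi ix)$ with $x$ a $\Gamma$-fixed point of the closed fundamental alcove, and $\mathcal J=\hat J\rtimes W_k$. In each simple factor, $x$ is the barycenter of a single orbit $o$ of vertices under the stabilizer of that factor in $\Gamma$. In particular the component of $s^{|o|m_o}$ in that factor is central.
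\end{lemme}

{\bf Proof.} (a) The commutator of $s$ with $\mathcal J$ is a cocycle with values in $Z(\hat G)$. It is a coboundary by definition if $k$ is local, and by the Hasse principle if $k$ is global. Multiplying $s$ by a central element, we make it trivial. The image of $s$ in $\hat G/\hat G_\der=\hat Z$ is then fixed by $\Gamma$. As $Z$ is induced, $\hat Z^\Gamma$ is connected, so it is the image of $Z(\hat G)^{\Gamma,0}$. A second modification puts $s$ in $\hat G_\der$.

(b) By ellipticity $s$ has finite order. So it is conjugate to $\exp(2\pi ix)$ for a unique $x$ in the closed alcove. If $g\rtimes w\in\mathcal J$, then $w(s)=g^{-1}sg$. The pinned action preserves the alcove, so $wx=x$. Hence $g$ centralizes $s$. Centralizers of semisimple elements of $\hat G_{\rm sc}$ are connected, so $g\in\hat J$.

The Lie algebra of $Z(\hat J)/Z(\hat G)$ is spanned by the directions of the facet containing $x$. Ellipticity says that $\Gamma$ fixes no such direction. In each factor the vertices of the facet therefore form one orbit, and $x$ is their barycenter.\qed

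\subsection{Neutral data}\label{setting}

From now until the end of section 3, $G$ is a quasi-split group over a number field $F$, with induced center $Z$ and with simply connected, absolutely simple derived group. We fix an inner twist $G'$ of $G$ and assume we are in one of two cases.

- The {\bf even case}: $G$ is of type $G_2$, ${}^1D_4$, ${}^3D_4$ or ${}^6D_4$. We set $p=2$.

- The {\bf odd case}: $G$ is of type ${}^2A_n$ or $E_6$, and $G'$ is of odd order. We set $p=3$.

An element of $\hat G_\der$ is {\bf neutral} if its order is odd in the even case, and a power of $2$ in the odd case. For a finite place $v$, the group $H^1(F_v,G_\ad)$ is dual to $Z(\hat G_\der)^{\Gamma_v}$ ([Ko2]). So in both cases the order of a neutral element is prime to the order of $\alpha_v$. An endoscopic datum is {\bf neutral} if it has a representative in which $s$ is neutral and commutes with $\mathcal J$. We always use such a representative. The principal datum $J=G$, $s=1$, is neutral.

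\begin{lemme}\label{H}
Up to equivalence, at most one elliptic endoscopic datum $H$ of $G$ over $F$ is not neutral. The group $H$ is of inner type $A$, and its element $s$ may be taken of order $p$. Every proper Levi subgroup of $H$ over $F$ is, as an endoscopic group, a proper Levi subgroup of $G$.
\end{lemme}

{\bf Proof.} We go through the orbits $o$ of lemma \ref{alcove}.

In the odd case, if $|o|m_o$ is a power of $2$, then the odd part of $s$ is central and fixed by $\Gamma$. Removing it, we see that the datum is neutral. This covers type ${}^2A_n$, and all orbits in type $E_6$ except the trivalent node. That node gives an element of order $3$ with centralizer of type $A_2^3$. The diagram automorphism of $E_6$ fixes one of the three branches pointwise and exchanges the other two. So $H$ is of inner type $A$.

In type $G_2$ the nontrivial elements have order $3$, or order $2$ with centralizer $A_1^2$. In type $D_4$ the trivalent node gives an element of order $2$ with centralizer $A_1^4$. The three outer nodes give central elements in type ${}^1D_4$. In the trialitarian types they form one orbit, which gives an element of order $3$.

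Let $L$ be a proper Levi subgroup of $H$. It is an elliptic endoscopic group, with the same element $s$, of a proper Levi subgroup $M$ of $G$. Apply lemma \ref{alcove} to $M$, whose center is induced. In the even case $M$ is of inner type $A$, so $s$ is central in $\hat M$. In the odd case the factors of $M$ are of type $A$ or $D$, with no triality. Then $s^4$ is central in $\hat M$, and so is $s$ because $s^3=1$. In both cases $L=M$.\qed\\

If there is no such $H$, the statements about $H$ below are to be ignored.

\subsection{Transfer factors}

Let $k=F_v$ and $\alpha=\alpha_v$. As $G_\der$ is simply connected, we may fix $L$-embeddings for all endoscopic data of $G$ and of its Levi subgroups ([La3]). The group $G(k)$ has a single class of Whittaker data. We use the corresponding normalization $\Delta$ of transfer factors ([KS], 5.3).

Let $\gamma\in G(k)$ and $\gamma'\in G'(k)$ be strongly regular and stably conjugate, and let $T$ be the centralizer of $\gamma$. Their relative position is a class ${\rm inv}(\gamma,\gamma')\in H^1(k,T/Z)$. The dual of $T/Z$ is a maximal torus of $\hat G_\der$. For a datum with $s\in\hat G_\der$ we may therefore set
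\begin{equation}\label{factor}
\Delta(\gamma_J,\gamma')=\Delta(\gamma_J,\gamma)\,\langle{\rm inv}(\gamma,\gamma'),s\rangle^{-1}.
\end{equation}
This is a special case of Kaletha's normalization ([Ka1], 5.3). For a global datum, the product of these factors over all places is the canonical adelic factor ([Ka2], 4.4). If $\alpha$ is trivial we identify $G'(k)$ with $G(k)$, and then the two normalizations agree.

We write $f^J$ and $f'^J$ for the transfers of test functions $f$ on $G(k)$ and $f'$ on $G'(k)$. Only their stable orbital integrals matter. We need two standard properties.\\

(T1) A Levi subgroup $L$ of $J$ is an elliptic endoscopic group, with the same $s$, of a Levi subgroup $M$ of $G$. The constant term of $f^J$ along $L$ is the transfer $f^L$ of the constant term of $f$ along $M$. The same holds for $f'$, with $f'^L=0$ if $M$ does not transfer to $G'$. If $k$ is $p$-adic and $M$ transfers, then $\alpha$ comes from a unique class $\alpha_M\in H^1(k,M/Z)$, which has the same order as $\alpha$.\\

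(T2) Let $k$ be $p$-adic. An {\bf equivalence} between two pairs $(M_1,L_1)$ and $(M_2,L_2)$ is an element $g\in\hat G$ which conjugates ${}^LM_1$ to ${}^LM_2$, $\mathcal L_1$ to $\mathcal L_2$, and $s_1$ to $zs_2$ with $z\in Z(\hat M_2)^\Gamma$. It determines an isomorphism $L_1\to L_2$ and a character, the latter comparing the two $L$-embeddings. Together they carry $f^{L_1}$ to $f^{L_2}$. No further scalar appears, because the Whittaker-normalized factor is compatible with transport of structure and depends on $s$ only modulo the center. If $s_1,s_2\in\hat G_\der$, then by (\ref{factor}) they carry $f'^{L_1}$ to $\langle\alpha_{M_2},z\rangle^{\pm1}f'^{L_2}$.

\subsection{The image of the $p$-adic transfer}

Let $k$ be $p$-adic. A {\bf type} is an equivalence class of pairs $(M,L)$, with $M$ a Levi subgroup of $G$ and $L$ an elliptic endoscopic datum of $M$. Let $SD(L)$ be the span of the unramified twists of the stable elliptic tempered virtual characters of $L(k)$. A linear form on $SD(L)$ is {\bf Paley-Wiener} if it is given by a test function on $L(k)$. Equivalently, in a basis stable under unramified twisting, it is supported on finitely many orbits and is a regular function on each of them. For $f$ on $G(k)$ we denote by $f[L]$ the form $\Sigma\mapsto\Sigma(f^L)$, and we define $f'[L]$ in the same way.

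The following theorem is due to Arthur ([Ar1], sections 5 and 6; see also [MW], I.4.11, I.4.12 and XI).

\begin{theo}\label{arthur}
{\rm (a)} Choose, for each type $(M,L)$, a Paley-Wiener form on $SD(L)$ invariant under the self-equivalences of the pair. Then there is a test function $f$ on $G(k)$ for which the $f[L]$ are the chosen forms.

{\rm (b)} If $J$ is quasi-split, the stable orbital integrals of a test function on $J(k)$ are determined by its values on the characters $\Ind_L^J\Sigma$, for $L$ a Levi subgroup of $J$ and $\Sigma\in SD(L)$.

{\rm (c)} The endoscopic transfer of a stable virtual character is a virtual character.
\end{theo}

\subsection{Archimedean character identities}\label{shelstad}

Let $k$ be Archimedean. Test functions are always finite under a maximal compact subgroup on both sides. For a Langlands parameter $\varphi$ of $G$, let $\Pi_\varphi(G')$ be the set of standard modules whose Langlands quotients form the $L$-packet of $\varphi$ on $G'(k)$. It may be empty. The standard modules form a basis of the Grothendieck group.

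For a parameter $\phi$ of an endoscopic group $J$, let $\Theta_\phi$ be the sum of the characters of the standard modules in $\Pi_\phi(J)$. The $\Theta_\phi$ span the stable virtual characters ([ABV], chapter 18). If $\varphi$ is the image of $\phi$, then
\begin{equation}\label{ecr}
\Theta_\phi(f'^J)=e(G')\sum_{\pi'\in\Pi_\varphi(G')}\langle s,\pi'\rangle\,\tr\pi'(f').
\end{equation}
Here $\langle\cdot,\pi'\rangle$ is a character of the component group of the centralizer of $\varphi$ in $\hat G_\der$. This component group is a $2$-group, because the centralizer is the fixed group of an involution (possibly trivial) of a connected reductive group. The same formula holds on $G$, where $\Pi_\varphi(G)$ has a {\bf generic member} for which $\langle\cdot,\pi\rangle=1$. For tempered parameters see [Sh] and [Ka1], 5.6. The general case follows by twisting and parabolic induction.

\subsection{Groups of inner type $A$}\label{typeA}

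Let $L$ be quasi-split of inner type $A$ over a local field $k$. A {\bf packet} of $L$ is the sum of the characters in an $L_\ad(k)$-orbit of essentially square integrable representations of $L(k)$.

By (\ref{sharp}), a packet is, up to a positive factor, the restriction of an essentially square integrable character of a product of general linear groups and a torus. This has the following consequences.

- Packets are stable. If $k$ is Archimedean, they are the sums over discrete $L$-packets. If $k$ is $p$-adic, they form a basis of $SD(L)$, which is preserved by isomorphisms and by twisting with characters.

- If $k$ is $p$-adic, the transfer of a packet to an inner form $L'$ is $e(L')$ times a nonnegative combination of irreducible characters. This is the local Jacquet-Langlands correspondence [DKV].

A {\bf standard character} of $H(k)$ is one of the form $\Ind_L^H\Sigma$, with $L$ a Levi subgroup of $H$ over $k$ and $\Sigma$ a packet of $L$.

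\section{Local results}

We keep the setting of section \ref{setting}, and $k=F_v$.

\subsection{The neutral transfer}

Let $k$ be $p$-adic. A type is {\bf neutral} if it has a representative $(M,L)$ whose element $s$ is neutral.

\begin{prop}\label{neutral}
Let $f'$ be a test function on $G'(k)$. Choose an invariant Paley-Wiener form for each type which is not neutral. There is a test function $f$ on $G(k)$ which has the chosen forms at these types, and satisfies $f[L]=f'[L]$ for every pair $(M,L)$ with $s$ neutral. Any such $f$ satisfies $f^J=f'^J$ for every neutral endoscopic datum $J$, elliptic or not.
\end{prop}

{\bf Proof.} Consider an equivalence $g$ between two pairs whose elements $s_1$ and $s_2$ are neutral, and write $gs_1g^{-1}=zs_2$. The elements $gs_1g^{-1}$ and $s_2$ commute, so $z$ is neutral. Its order is prime to that of $\alpha_M$, whence $\langle\alpha_M,z\rangle=1$.

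By (T2), the forms $f'[L]$ for $s$ neutral thus correspond to each other under all equivalences, exactly as the forms coming from a function on $G(k)$ do. In particular they are invariant under self-equivalences. Theorem \ref{arthur} (a) now gives $f$.

Let $J$ be neutral and $L$ a Levi subgroup of $J$. By (T1),
$$(\Ind_L^J\Sigma)(f^J)=f[L](\Sigma)=f'[L](\Sigma)=(\Ind_L^J\Sigma)(f'^J)$$
for all $\Sigma\in SD(L)$. We conclude by theorem \ref{arthur} (b).\qed\\

Taking the chosen forms to be zero gives a linear map $f'\mapsto f$, well defined on orbital integrals. By theorem \ref{arthur}, its transpose $\lj_v$ sends virtual characters of $G(k)$ to virtual characters of $G'(k)$. It plays the role of the map $\lj$ of [Ba].

\subsection{Domination at a finite place}

\begin{theo}\label{padic}
Let $k$ be $p$-adic. Let $f'$ be the characteristic function of a compact open subgroup $K$ of $G'(k)$, and $\Phi$ a finite set of standard characters of $H(k)$. There is a test function $f$ on $G(k)$ such that

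{\rm (a)} $f^J=f'^J$ for every neutral $J$;

{\rm (b)} $e(G')\Theta(f^H)\geq0$ for every standard character $\Theta$ of $H(k)$;

{\rm (c)} $e(G')\Theta(f^H)\geq|\Theta(f'^H)|$ for every $\Theta\in\Phi$.
\end{theo}

{\bf Proof.} Let $\Theta=\Ind_L^H\Sigma$ be a standard character, and $M$ the Levi subgroup of $G$ attached to $L$ by (T1). Then
$$\Theta(f^H)=f[L](\Sigma),\qquad \Theta(f'^H)=f'[L](\Sigma).$$

We first note that the type $(M,L)$ is neutral only if $L=M$. Indeed, if it is neutral, then $s=zs_1$ with $s_1$ neutral and $z\in Z(\hat M)\cap\hat G_\der$. The order of $s$ is $p$ and that of $s_1$ is prime to $p$. So $s$ is the $p$-part of $z$, and is central in $\hat M$.

We now choose the forms in proposition \ref{neutral}. Let $C$ be the maximum of $|\Theta(f'^H)|$ over $\Theta\in\Phi$. Consider a type $(M,L)$ with $L\neq M$ which arises from a Levi subgroup of $H$. The group $L$ is of inner type $A$. Let $X$ be the smallest set of packets of $L$ which is stable under unramified twists and self-equivalences, and contains the packets coming, through an equivalence, from elements of $\Phi$ of this type. It is a finite union of orbits under unramified twisting.

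We take the form which is $e(G')C$ on $X$ and zero on the other packets. It is Paley-Wiener. It is invariant because, by (T2), equivalences permute the packets without introducing scalars. For the remaining types which are not neutral we take zero.

Let $f$ be given by proposition \ref{neutral}. Then (a) holds. If $L\neq M$, then $e(G')\Theta(f^H)$ is $0$ or $C$, and it is $C$ when $\Theta\in\Phi$. This gives (b) and (c) for these $\Theta$.

Suppose $L=M$. Then $s$ is central in $\hat M$, and the pair is equivalent to the principal one, which has $s=1$. Under this equivalence $\Sigma$ becomes a packet $\Sigma_1$ of $M$. If $M$ does not transfer to $G'$, then $\Theta(f^H)=\Theta(f'^H)=0$.

Otherwise let $M'$ be the corresponding Levi subgroup of $G'$. We have $e(M')=e(G')$ ([Ko1]). By section \ref{typeA}, the transfer of $\Sigma_1$ to $M'$ is $e(G')\Sigma'$, where $\Sigma'$ is a nonnegative combination of irreducible characters. The number $n=(\Ind_{M'}^{G'}\Sigma')(f')$ is nonnegative, since the trace of $f'$ in a representation is ${\rm vol}(K)$ times the dimension of the space of $K$-fixed vectors. The principal pair is neutral, so the definition of $f$ and (T2) give
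$$\Theta(f^H)=e(G')\,n,\qquad\Theta(f'^H)=\langle\alpha_M,s\rangle^{\pm1}e(G')\,n.$$
This proves (b) and (c) in the remaining case.\qed

\subsection{Domination at an infinite place}

Let $k$ be Archimedean and $\nu$ an infinitesimal character of $G(k)$. We say that an infinitesimal character of an endoscopic group lies {\bf over} $\nu$ if its image is $\nu$. Only finitely many irreducible representations have infinitesimal character $\nu$. By linear independence of characters, the traces of a test function on them, or on the corresponding standard modules, may be prescribed at will.

\begin{theo}\label{real}
Let $f'$ be a test function on $G'(k)$ with trace $1$ on every irreducible representation of infinitesimal character $\nu$. There is a test function $f$ on $G(k)$ such that

{\rm (a)} $\Theta(f^J)=\Theta(f'^J)$ for every neutral $J$ and every stable virtual character $\Theta$ of $J(k)$ with infinitesimal character over $\nu$;

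{\rm (b)} $e(G')\Theta(f^H)\geq|\Theta(f'^H)|$ for every standard character $\Theta$ of $H(k)$ with infinitesimal character over $\nu$.
\end{theo}

{\bf Proof.} Let $\varphi$ be a parameter with infinitesimal character $\nu$. For $\pi'\in\Pi_\varphi(G')$, the trace $\tr\pi'(f')$ is the length of $\pi'$. Let $n_\varphi\geq0$ be the sum of these lengths. By (\ref{ecr}), if $\phi$ is a parameter of $J$ with image $\varphi$, then
\begin{equation}\label{bound}
|\Theta_\phi(f'^J)|\leq n_\varphi,\qquad\text{and}\qquad\Theta_\phi(f'^J)=e(G')n_\varphi\ \text{ if $s$ has odd order.}
\end{equation}

In the odd case $G'(k)=G(k)$, and we take $f=f'$. Then (a) is trivial. The element $s$ of $H$ has order $3$, so (b) follows from (\ref{bound}).

In the even case, choose $f$ so that, for each $\varphi$ with infinitesimal character $\nu$, its trace is $e(G')n_\varphi$ on the generic member of $\Pi_\varphi(G)$ and zero on the other members. The identity (\ref{ecr}) for $G$ gives $\Theta_\phi(f^J)=e(G')n_\varphi$ for every $J$ and every $\phi$ with image $\varphi$. Neutral elements have odd order, so both (a) and (b) follow from (\ref{bound}).\qed

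\section{Basic facts and notations (global)}

\subsection{Satake parameters}\label{satake}

Let $G'$ be any reductive group over $F$. An automorphic representation $\pi'$ has a family $c(\pi')=(c_v)$ of Satake parameters, defined for almost all $v$. We identify two families which agree almost everywhere.

A family is {\bf automorphic for $G'$} if it is of the form $c(\pi')$. It is {\bf Eisenstein for $G'$} if it is the image of an automorphic family for a proper Levi subgroup. By [La2], an Eisenstein family is automorphic, and every automorphic family is the image of the family of a cuspidal representation of some Levi subgroup. We allow twists by non-unitary characters.

Let $G_1\subset G_2$ be reductive groups with the same derived group. We use two facts.

(C1) Every cuspidal representation of $G_1(\A)$ occurs in the restriction of a cuspidal representation of $G_2(\A)$. This is a theorem of Labesse and Schwermer ([LS], theorem 1.1.1).

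(C2) If a family is automorphic for $G_2$, its image in ${}^LG_1$ is automorphic for $G_1$. To see this, take a nonzero automorphic form on $G_2(\A)$ with these Hecke eigenvalues. Some right translate of it has nonzero restriction to $G_1(\A)$. This restriction is a Hecke eigenform, with the required eigenvalues, at almost all places.

\subsection{The stable trace formula}

Let $G$ be quasi-split and $G'$ an inner form. Let $S$ be a sufficiently large finite set of places, $\nu$ an infinitesimal character at infinity, and $c=(c_v)_{v\notin S}$ a family of Satake parameters. Test functions live on $G'(F_S)$ and are extended by the unit of the spherical Hecke algebra outside $S$.

We denote by $I^{G'}_{\nu,c}$ the part of the discrete trace formula attached to $\nu$ and $c$. It is a linear combination of characters of automorphic representations with these invariants. The terms which do not come from the cuspidal spectrum have Eisenstein families. So, if $c$ is not Eisenstein for $G'$, then
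\begin{equation}\label{cusp}
I^{G'}_{\nu,c}(f')=\sum_{\pi'}m(\pi')\,\tr\pi'_S(f'),
\end{equation}
where $\pi'$ runs over the cuspidal representations with invariants $\nu$ and $c$, and $m(\pi')$ is the multiplicity. As usual, a unitary character of the split component of the center is fixed; it is determined by $\nu$.

We use the stabilization in the following form ([Ar2]; [MW], X.8.1).

\begin{theo}\label{stf}
For every test function $f'$,
$$I^{G'}_{\nu,c}(f')=\sum_J\iota(J)\,SI^J_{\nu,c}(f'^J),$$
where $J$ runs over the elliptic endoscopic data of $G$ which are unramified outside $S$. The constants $\iota(J)$ are positive. The distribution $SI^J_{\nu,c}$ is the sum of the stable discrete distributions $SI^J_{\nu_1,c_1}$ of $J$ over the pairs $(\nu_1,c_1)$ with image $(\nu,c)$. It is a stable linear combination of characters, with finitely many nonzero terms on each test function. Neither $\iota(J)$ nor $SI^J_{\nu,c}$ depends on the inner form $G'$, which may be $G$ itself.
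\end{theo}

The references use $K$-groups. We apply them to functions which vanish on the other components.

\section{Global results}

\subsection{The stable spectrum of $H$}

In this subsection and the next, $G$ and $G'$ are as in section \ref{setting}. We take $S$ so large that $H$ is unramified outside $S$ and
\begin{equation}\label{class}
H_\ad(\A)=H_\ad(F)\,H_\ad(F_S)\prod_{v\notin S}H_\ad(O_v).
\end{equation}

\begin{prop}\label{positive}
Assume $c$ is not Eisenstein for $G$. Then
$$SI^H_{\nu,c}=\sum_ja_j\bigotimes_{v\in S}\Theta_{j,v},$$
where $a_j>0$ and $\Theta_{j,v}$ is a standard character of $H(F_v)$, with infinitesimal character over $\nu_v$ if $v$ is infinite. Only finitely many terms are nonzero on a given test function. The sum is empty if $c$ is not the image of an automorphic family for $H$.
\end{prop}

{\bf Proof.} Fix a pair $(\nu_1,c_1)$ for $H$ with image $(\nu,c)$. Let $\Omega$ be the quotient of $H_\ad(F_S)$ by the image of $H(F_S)$. It is a finite group, which acts by conjugation on invariant distributions. We claim that
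\begin{equation}\label{average}
SI^H_{\nu_1,c_1}=\frac1{|\Omega|}\sum_{g\in\Omega}g\cdot I^H_{\nu_1,c_1}.
\end{equation}

Apply theorem \ref{stf} to the group $H$. The principal term is stable, hence fixed by $\Omega$. Let $(J,\mathcal J,t)$ be an elliptic datum of $H$, unramified outside $S$, with $J\neq H$. Lift the image of $t$ in $\hat H_\ad$ to $\hat H_{\rm sc}$. The commutator of this lift with $\mathcal J$ is a class in $H^1(W_F,Z(\hat H_{\rm sc}))$. It defines an automorphic character $\omega_J$ of $H_\ad(\A)$, unramified outside $S$. The group $\Omega$ acts on the term of $J$ through $\omega_J^{\pm1}$ ([MW], I.2.7).

We check that $\omega_J\neq1$. Write $H_\ad=\prod_i\Res_{F_i/F}PGL_{n_i}$. By Shapiro's lemma the class is a family of characters $\omega_i$ of the groups $W_{F_i}$, and $\omega_J=\prod_i\omega_i\circ\det$. If $\omega_J$ were trivial, so would be the class, and a suitable lift of $t$ would commute with $\mathcal J$. In inner type $A$ all orbits of vertices are points with coefficient $1$. Lemma \ref{alcove} (b) would then make $t$ central, contrary to $J\neq H$.

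By (\ref{class}), $\omega_J$ is already nontrivial on $\Omega$. Averaging over $\Omega$ therefore kills the term of $J$, and (\ref{average}) follows.

The family $c_1$ is not Eisenstein for $H$. Otherwise it would come from a proper Levi subgroup of $H$, which is a Levi subgroup of $G$ by lemma \ref{H}. The $L$-embedding differs from the standard one at most by an automorphic character of that Levi subgroup, so $c$ would be Eisenstein for $G$. By (\ref{cusp}), $I^H_{\nu_1,c_1}$ is thus a sum of characters of cuspidal representations $\tau$ of $H(\A)$, with positive coefficients.

It remains to compute the average of $\tau_v$ under $H_\ad(F_v)$. Use (\ref{sharp}) for $H$, and (C1). The pull-back of $\tau$ occurs in the restriction of a cuspidal representation $\tilde\tau$ of a product of general linear groups and a torus. This product maps onto $H_\ad(F_v)$ at each place. So the average of $\tau_v$ is a positive multiple of the restriction of $\tilde\tau_v$.

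Now $\tilde\tau_v$ is generic, hence fully induced from an essentially square integrable representation of a Levi subgroup ([Ze], [Vo]). Restriction commutes with parabolic induction. The average is therefore a positive multiple of a standard character.

For the finiteness, note that only finitely many $\nu_1$ lie over $\nu$, and that cusp forms of given level, $K$-types and infinitesimal character form a finite-dimensional space.\qed

\subsection{The inequality}

\begin{theo}\label{inequality}
Assume $c$ is not Eisenstein for $G$ or for $G'$. Let $f'=\otimes_{v\in S}f'_v$, where $f'_v$ is the characteristic function of a compact open subgroup for $v$ finite, and is as in theorem \ref{real} for $v$ infinite. There is a test function $f$ on $G(F_S)$ such that
$$0\leq I^{G'}_{\nu,c}(f')\leq{\rm Re}\,I^G_{\nu,c}(f).$$
Consequently, if $G'(\A)$ has a cuspidal representation with invariants $\nu$ and $c$, then so has $G(\A)$.
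\end{theo}

{\bf Proof.} The first inequality follows from (\ref{cusp}).

Write $SI^H_{\nu,c}$ as in proposition \ref{positive}. The set $\mathcal I$ of indices $j$ with $\prod_v\Theta_{j,v}(f'^H_v)\neq0$ is finite. For $v\in S$ finite, let $f_v$ be given by theorem \ref{padic} with $\Phi=\{\Theta_{j,v}:j\in\mathcal I\}$. For $v$ infinite, let $f_v$ be given by theorem \ref{real}. Set $f=\otimes_vf_v$.

A neutral global datum $J$ is neutral at every place, with the same element $s$. By the assertions (a) of the two theorems, $SI^J_{\nu,c}(f^J)=SI^J_{\nu,c}(f'^J)$. We subtract the formulas of theorem \ref{stf} for $G$ and $G'$. By lemma \ref{H} only the datum $H$ remains:
\begin{equation}\label{difference}
I^G_{\nu,c}(f)-I^{G'}_{\nu,c}(f')=\iota(H)\sum_ja_j\Big(\prod_{v\in S}\Theta_{j,v}(f_v^H)-\prod_{v\in S}\Theta_{j,v}(f'^H_v)\Big).
\end{equation}

The product of the signs $e(G'_v)$ over $v\in S$ is $1$ ([Ko1]). So the first product in the $j$-th term equals $\prod_ve(G'_v)\Theta_{j,v}(f^H_v)$, and each of these factors is nonnegative. If $j\notin\mathcal I$, the second product is zero. If $j\in\mathcal I$, each factor of the first product is at least the absolute value of the corresponding factor of the second. Every term of (\ref{difference}) therefore has nonnegative real part. This is the second inequality.

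Suppose $\pi'$ is cuspidal with invariants $\nu$ and $c$. Choose the compact open subgroups so small that $\pi'$ has fixed vectors. Then $I^{G'}_{\nu,c}(f')>0$, so $I^G_{\nu,c}\neq0$. We conclude by (\ref{cusp}) for $G$.\qed

\subsection{The global transfer}

We now drop the assumptions of section \ref{setting}.

\begin{theo}\label{main}
Let $G'$ be a connected reductive group over a number field $F$, with quasi-split inner form $G$. Write $G'_\ad=\prod_i\Res_{F_i/F}G'_i$ with $G'_i$ absolutely simple. Assume that each $G'_i$ is of inner type $A$, or of type $G_2$, ${}^1D_4$, ${}^3D_4$ or ${}^6D_4$, or of odd order. Then every automorphic representation of $G'(\A)$ has a weak transfer to $G(\A)$.
\end{theo}

{\bf Proof.} The hypothesis passes to Levi subgroups. Indeed, the proper Levi subgroups in the first two cases are of inner type $A$. In the third case, a Levi subgroup $M'$ is quasi-split at infinity. Its class at a finite place is the image of $\alpha_M$, so it has odd order.

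We argue by induction on $\dim G'_\der$, for all number fields at once. Let $c$ be automorphic for $G'$. If $c$ is Eisenstein, it comes from a proper Levi subgroup $M'$. By induction it comes from the quasi-split form $M$ of $M'$. As $M$ is a Levi subgroup of $G$, the family $c$ is automorphic for $G$. We may therefore assume $c=c(\pi')$ with $\pi'$ cuspidal.\\

We next reduce to the groups $\tilde G'_i$ of section \ref{induced}. Assume the theorem holds for them. Pull $\pi'$ back to $G'^\sharp(\A)$. By (C1), it occurs in the restriction of a cuspidal representation $(\otimes_i\pi'_i)\otimes\chi$ of $\tilde G'(\A)\times G^\sharp_{\rm ab}(\A)$. Let $\pi_i$ be a weak transfer of $\pi'_i$. Apply (C2) to $(\otimes_i\pi_i)\otimes\chi$. We obtain an automorphic representation $\pi^\sharp$ of $G^\sharp(\A)$ whose family is the image of $c$.

Let $P$ be the kernel of $G^\sharp\to G$. The central character of $\pi^\sharp$ is trivial on $P(F_v)$ for almost all $v$. As $P$ is induced, it is trivial on $P(\A)$ by weak approximation. Since $G(\A)=G^\sharp(\A)/P(\A)$ and $G(F)=G^\sharp(F)/P(F)$, the representation $\pi^\sharp$ descends to a weak transfer of $\pi'$.\\

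So let $G'$ be one of the groups $\tilde G'_i$. If it is of inner type $A$, then $G'=GL_r(D)$, and the theorem is that of [Ba] and [BR].

Suppose $G'$ is of odd order and not of type $A$ or $E_6$. The center of the simply connected group is then a $2$-group, so all the $\alpha_v$ are trivial. By the Hasse principle for adjoint groups, $G'=G$ and there is nothing to prove.

In all other cases we are in the setting of section \ref{setting}. If $c$ is Eisenstein for $G'$, we have already concluded by induction. If it is Eisenstein for $G$, it is automorphic for $G$. Otherwise, twist $\pi'$ by a character so that it is unitary, and take $S$ so large that $\pi'$ is unramified outside $S$. Theorem \ref{inequality} then provides a cuspidal weak transfer.\qed

\begin{cor}
Every automorphic representation of $G'(\A)$ has a weak transfer to $G(\A)$ in each of the following cases:

{\rm (a)} $G'$ becomes quasi-split over a finite extension of $F$ of odd degree;

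{\rm (b)} $G'$ is quasi-split at infinity, and each of its simple factors is of type $G_2$, ${}^3D_4$, ${}^6D_4$, $F_4$, $E_6$ or $E_8$.
\end{cor}

{\bf Proof.} (a) Each $G'_i$ becomes quasi-split over an extension of odd degree of $F_i$. Above any place there is a place of odd local degree. So $\alpha_v$ is trivial if $v$ is infinite. If $v$ is finite, $\alpha_v\in H^1(F_v,G_\ad)\simeq H^2(F_v,Z(G_{\rm sc}))$ is killed by an odd integer, by restriction and corestriction.

(b) In types $F_4$, $E_6$ and $E_8$, the center of the simply connected group has odd order. These factors are therefore of odd order.\qed\\

Away from the Eisenstein families and from those which come from $H$, one recovers an exact identity as for $GL_n$, and with it the image of the transfer.

\begin{prop}
Let $G$ and $G'$ be as in section \ref{setting}, with $G'$ quasi-split at infinity. Assume $c$ is neither Eisenstein for $G$ nor the image of an automorphic family for $H$. Let $\lj$ be the product of the maps $\lj_v$ at the places where $\alpha_v\neq1$ and of the identity at the other places of $S$. Then
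$$\sum_{\pi'}m(\pi')\,\tr\pi'_S=\sum_\pi m(\pi)\,\lj(\tr\pi_S),$$
the sums being over the cuspidal representations of $G'(\A)$ and $G(\A)$ with invariants $\nu$ and $c$. In particular $(\nu,c)$ occurs for $G'$ if and only if the right side is nonzero.
\end{prop}

{\bf Proof.} By theorem \ref{main} for Levi subgroups, $c$ is not Eisenstein for $G'$. By proposition \ref{positive}, $SI^H_{\nu,c}=0$. By proposition \ref{neutral}, the other terms of theorem \ref{stf} agree for $f'$ and its image under the transpose of $\lj$. It remains to apply (\ref{cusp}) to both groups.\qed

\subsection{Further comments}\label{comments}

The global input specific to our groups is proposition \ref{positive}. It requires the endoscopic groups which are not neutral to be of inner type $A$, and their proper Levi subgroups to be Levi subgroups of $G$. For $E_7$ the first condition fails, because of the endoscopic group of type $D_6\times A_1$. For the real form $E_{6(-26)}$ the group of type $A_5\times A_1$ is no longer neutral, and the second condition fails.

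The following example is not used above. It suggests that some positivity on the endoscopic groups is needed in general. Let $\pi_1,\pi_2,\pi_3$ be distinct cuspidal representations of $PGL_2$. Suppose $\pi_1$ is square integrable only at a finite place $v_1$, $\pi_2$ only at another finite place $v_2$, and $\pi_3$ nowhere. Let $a$ be the stable multiplicity of $\pi_1\boxplus\pi_2\boxplus\pi_3$ on $SO_7$, and $a_{ij}$ that of $\pi_i\boxplus\pi_j$ on $SO_5$, normalized so that their values given by [Ar3] are $1$. The multiplicities on the split $SO_7$ and on its inner form ramified at $v_1$ and $v_2$ are respectively
$$\tfrac14(a+a_{12}+a_{13}+a_{23})\qquad\text{and}\qquad\tfrac14(a+a_{12}-a_{13}-a_{23}).$$
The values $a=a_{12}=1$, $a_{13}=a_{23}=-1$ would also make all multiplicities on $SO_5$ and $SO_7$ nonnegative integers. Yet they would give $0$ on the split group and $1$ on the inner form. These values are excluded by the comparison with twisted $GL_N$, and not by the stable trace formulas of the orthogonal groups alone.

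\section{Bibliography}

[ABV] J. Adams, D. Barbasch, D. Vogan, {\it The Langlands classification and irreducible characters for real reductive groups}, Progress in Math. 104, Birkh\"auser (1992).

[AC] J. Arthur, L. Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120 (1989).

[Ar1] J. Arthur, On local character relations, {\it Selecta Math.} 2 (1996), 501-579.

[Ar2] J. Arthur, A stable trace formula III. Proof of the main theorems, {\it Ann. of Math.} 158 (2003), 769-873.

[Ar3] J. Arthur, {\it The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publ. 61 (2013).

[Ba] A. I. Badulescu, Global Jacquet-Langlands correspondence, multiplicity one and classification of automorphic representations, with an appendix by N. Grbac, {\it Invent. Math.} 172 (2008), 383-438.

[BR] A. I. Badulescu, D. Renard, Unitary dual of $GL(n)$ at Archimedean places and global Jacquet-Langlands correspondence, {\it Compositio Math.} 146 (2010), 1115-1164.

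[CL] P.-H. Chaudouard, G. Laumon, Le lemme fondamental pond\'er\'e I, {\it Compositio Math.} 146 (2010); II, {\it Ann. of Math.} 176 (2012).

[Da] R. Dalal, Counting discrete, level-1, quaternionic automorphic representations on $G_2$, {\it J. Inst. Math. Jussieu}.

[DKV] P. Deligne, D. Kazhdan, M.-F. Vign\'eras, Repr\'esentations des alg\`ebres centrales simples $p$-adiques, in {\it Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann (1984).

[HD] C. Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

[Ka1] T. Kaletha, Rigid inner forms of real and $p$-adic groups, {\it Ann. of Math.} 184 (2016), 559-632.

[Ka2] T. Kaletha, Global rigid inner forms and multiplicities of discrete automorphic representations, {\it Invent. Math.} 213 (2018), 271-369.

[KMSW] T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, Endoscopic classification of representations: inner forms of unitary groups, arXiv:1409.3731.

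[Ko1] R. Kottwitz, Sign changes in harmonic analysis on reductive groups, {\it Trans. Amer. Math. Soc.} 278 (1983), 289-297.

[Ko2] R. Kottwitz, Stable trace formula: elliptic singular terms, {\it Math. Ann.} 275 (1986), 365-399.

[KrS] A. Kret, S. W. Shin, Galois representations for general symplectic groups, {\it J. Eur. Math. Soc.} 25 (2023), 75-152.

[KS] R. Kottwitz, D. Shelstad, {\it Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).

[La1] R. P. Langlands, Problems in the theory of automorphic forms, in Lecture Notes in Math. 170, Springer (1970), 18-61.

[La2] R. P. Langlands, On the notion of an automorphic representation, Proc. Symp. Pure Math. 33, part 1 (1979), 203-207.

[La3] R. P. Langlands, Stable conjugacy: definitions and lemmas, {\it Canad. J. Math.} 31 (1979), 700-725.

[Lab] J.-P. Labesse, {\it Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

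[LL] J.-P. Labesse, R. P. Langlands, $L$-indistinguishability for $SL(2)$, {\it Canad. J. Math.} 31 (1979), 726-785.

[LS] J.-P. Labesse, J. Schwermer, Central morphisms and cuspidal automorphic representations, {\it J. Number Theory} 205 (2019), 170-193.

[MW] C. Moeglin, J.-L. Waldspurger, {\it Stabilisation de la formule des traces tordue}, Progress in Math. 316 and 317, Birkh\"auser (2016).

[Sh] D. Shelstad, Tempered endoscopy for real groups III: inversion of transfer and $L$-packet structure, {\it Represent. Theory} 12 (2008), 369-402.

[Shi] S. W. Shin, Weak transfer from classical groups to general linear groups, {\it Essential Number Theory} 3 (2024).

[Vo] D. Vogan, Gelfand-Kirillov dimension for Harish-Chandra modules, {\it Invent. Math.} 48 (1978), 75-98.

[Ze] A. Zelevinsky, Induced representations of reductive $p$-adic groups II, {\it Ann. Sci. \'Ec. Norm. Sup.} 13 (1980), 165-210.

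\end{document}
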